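\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\def\cC{\mathscr{C}}\def\cD{\mathscr{D}}\def\cF{\mathscr{F}}\def\cH{\mathscr{H}}
\def\cL{\mathscr{L}}\def\cM{\mathscr{M}}\def\cS{\mathscr{S}}\def\cT{\mathscr{T}}
\def\cU{\mathscr{U}}\def\cX{\mathscr{X}}
\def\BZ{\mathbb{Z}}\def\BC{\mathbb{C}}\def\BG{\mathbb{G}}
\def\add{\operatorname{add}}\def\per{\operatorname{per}}\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}\def\End{\operatorname{End}}\def\Ext{\operatorname{Ext}}
\def\H{\operatorname{H}}\def\HH{\operatorname{HH}}\def\HP{\operatorname{HP}}
\def\ch{\operatorname{ch}}\def\tr{\operatorname{tr}}\def\id{\operatorname{id}}
\def\Ind{\operatorname{Ind}}\def\Cl{\operatorname{Cl}}\def\GL{\operatorname{GL}}
\def\gr{\mathrm{gr}}\def\mod{\mathsf{mod}}\def\sCM{\underline{\operatorname{CM}}}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
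\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[The number of summands]{The number of summands of cluster tilting objects in higher homological algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cluster category, cluster tilting object, cobordism hypothesis, graded Cartan determinant, $(n+2)$-angulated category, quotient singularity}

\begin{abstract}
Two basic $2$-cluster tilting objects in the same cluster category have equally many summands. For $n \geqslant 3$, the corresponding statement about $n$-cluster tilting objects has been known only in special cases.

\medskip\noindent
We prove it for every $n$ and every generalised cluster category of a finite dimensional algebra, in characteristic zero. The number of summands is the number of simple modules. We also treat derived categories, and deduce that every $(d-1)$-cluster tilting module over an isolated Gorenstein quotient singularity $k[[x_1,\ldots,x_d]]^G$ has as many summands as $G$ has irreducible representations.

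\medskip\noindent
The proof compactifies a cluster tilting subcategory to a smooth and proper graded dg algebra. A genus one relation in its topological field theory then determines the graded Cartan determinant.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Iyama's higher homological algebra \cite{I1}, \cite{I2}, \cite{I3} replaces a module category or a derived category by an $n$-cluster tilting subcategory. The model case is an $n$-representation finite algebra $\Lambda$, with its $n$-abelian category $\cM(\Lambda)$ and its $(n+2)$-angulated category $\cC(\Lambda)$. J\o rgensen \cite{J} defined torsion classes and aisles in these categories with a higher tilting theory in view. The present paper concerns one of the first facts one would ask of such a theory: that the number of summands is an invariant.

Basic tilting objects have equally many indecomposable summands because these form a basis of the Grothendieck group. The summands of a cluster tilting object do not form such a basis, so another argument is needed. For $n=2$ there are two, by Iyama \cite[sec.\ 5]{I2} and by Dehy and Keller \cite{DK}. Both use that one $2$-cluster tilting object has a two-term resolution by another. For $n \geqslant 3$ the resolutions are longer, and these arguments break down.

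The number is known to be constant for higher cluster categories of hereditary algebras \cite{W}, \cite{ZZ}. It is also constant among the cluster tilting objects which lift to silting objects, see \cite{AI} and \cite{IYa}, but Hanihara and Iyama \cite{HaI} showed that such lifts do not always exist. As far as we know, the question has remained open for the generalised cluster categories of Amiot \cite{A} and Guo \cite{G}. We settle it in characteristic zero.

Throughout, $n \geqslant 2$ is an integer and $k$ is an algebraically closed field of characteristic zero. The suspension functor is $\Sigma$ and the Serre functor is $\nu$.

\begin{Definition}
\label{def:finite}
Let $\Lambda$ be a finite dimensional algebra of finite global dimension or, more generally, a smooth and proper connective dg algebra. Set $\theta = \Sigma^n\nu^{-1}$, an autoequivalence of the perfect derived category $\per\Lambda$. We call $\Lambda$ {\em $\nu_n$-finite} if, for some $e \geqslant 1$, the cohomology of $\theta^e\Lambda$ is concentrated in negative degrees.
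\hfill $\Box$
\end{Definition}

For algebras of global dimension at most $n$ this is the usual $\tau_n$-finiteness of \cite{I3}. It holds for $n$-representation finite algebras, and for all algebras of global dimension less than $n$. We write $r$ for the number of simple $\H^0(\Lambda)$-modules. Each $n$-cluster tilting subcategory of $\per\Lambda$ is stable under $\theta$, and our main result counts the orbits.

\begin{Theorem}[=Theorem \ref{thm:orbits}]
\label{thm:A}
Let $\Lambda$ be $\nu_n$-finite. If an $n$-cluster tilting subcategory of $\per\Lambda$ has finitely many $\theta$-orbits of indecomposable objects, then it has exactly $r$.
\end{Theorem}

The generalised cluster category $\Cl_n(\Lambda)$ is the triangulated hull of the orbit category $\per\Lambda/\theta$.

\begin{Theorem}[=Theorem \ref{thm:cluster}]
\label{thm:B}
Let $\Lambda$ be $\nu_n$-finite. Each basic $n$-cluster tilting object in $\Cl_n(\Lambda)$ has exactly $r$ indecomposable summands.
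\end{Theorem}

For an $n$-representation finite algebra, Theorem \ref{thm:A} shows that the size of $\cM(\Lambda)$ can be read off any $(n+2)$-angulated subcategory of the standard kind and of finite type in the derived category, see Theorem \ref{thm:angulated}. It also gives the following numerical form of the McKay correspondence. Recall that the modules in question are the Cohen--Macaulay generators giving noncommutative crepant resolutions \cite[thm.\ 5.2.1]{I2}.

\begin{Theorem}[=Corollary \ref{cor:McKay}]
Let $d \geqslant 3$, and let $G \subseteq \operatorname{SL}_d(k)$ be a non-trivial finite group acting freely on $k^d \setminus 0$. For each basic $(d-1)$-cluster tilting Cohen--Macaulay module over $k[[x_1,\ldots,x_d]]^G$, the number of indecomposable summands is the number of irreducible representations of $G$.
\end{Theorem}

The proof of Theorem \ref{thm:A} has two halves. From a cluster tilting subcategory with $s$ orbits we construct a smooth and proper $\BZ$-graded dg algebra whose graded Cartan determinant is $\pm t^{(r-s)/2}$. We then show, in Theorem \ref{thm:det}, that the exponent in such a determinant must vanish. For ordinary algebras, the second half reads as follows. It is elementary for non-negative gradings, but we need gradings with weights of both signs.

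\begin{Theorem}[=Corollary \ref{cor:Cartan}]
The graded Cartan determinant of a finite dimensional algebra of finite global dimension, with an arbitrary $\BZ$-grading, is $\pm1$.
\end{Theorem}

Theorem \ref{thm:det} comes from the fact that the modular discriminant has weight $12$. We apply this to the framed field theory of a smooth and proper dg algebra. The idea is modelled on the Libgober--Wood identity \cite{LW} and the ``$1/12$-axiom'' of Losev and Shadrin \cite{LS}, and the formalism is that of secondary traces \cite{BN}, \cite{TV}. The proof uses Lurie's cobordism hypothesis \cite{L} in dimension two, in the form stated in Theorem \ref{thm:Lurie}, and Kaledin's degeneration theorem \cite{Ka}.

Two questions remain. We do not know whether Theorem \ref{thm:B} holds in positive characteristic. Nor do we know whether it holds for all algebraic $n$-Calabi--Yau categories, since our argument needs a grading.

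Section \ref{sec:background} collects background. Section \ref{sec:det} proves the result on determinants. Sections \ref{sec:Gamma} and \ref{sec:compact} construct the graded dg algebra, and Section \ref{sec:count} proves Theorems \ref{thm:A} and \ref{thm:B}. Sections \ref{sec:ex1} and \ref{sec:ex2} treat $n$-representation finite algebras and singularities.

Complexes are cohomological, and {\em connective} means that $\H^i=0$ for $i>0$. The word {\em graded} refers to an additional $\BZ$-grading by {\em weight}. Modules are right modules, and tensor products are derived.

\section{Background}
\label{sec:background}

A full subcategory $\cU$ of a triangulated category is {\em $n$-cluster tilting} if it is functorially finite and
\[
\cU=\{X \mid \Hom(\cU,\Sigma^iX)=0,\ 0<i<n\}
=\{X \mid \Hom(X,\Sigma^i\cU)=0,\ 0<i<n\}.
\]
An object $T$ is $n$-cluster tilting if $\add(T)$ is.

\begin{Lemma}[{Iyama and Yoshino \cite[sec.\ 3]{IYo}}]
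\label{lem:IY}
Let $\cU$ be $n$-cluster tilting in $\per\Lambda$. Then $\theta\cU=\cU$. Given $X_0$, form triangles $X_{i+1}\to U_i\to X_i\to\Sigma X_{i+1}$ in which $U_i\to X_i$ is a right $\cU$-approximation. Then $X_{n-1}\in\cU$. The dual statement also holds.
\end{Lemma}

Derived categories will be viewed as $k$-linear stable $\infty$-categories, and functors between them preserve colimits. A {\em graded category} is one with an autoequivalence $(1)$, and a {\em graded functor} comes with an isomorphism commuting it with $(1)$. We set
\[
\RHom^{\gr}(X,Y)=\bigoplus_{j\in\BZ}\RHom(X,Y(j)),
\qquad \End^{\gr}(X)=\RHom^{\gr}(X,X).
\]
For a graded dg algebra $A$, let $\cD(A)$ be the derived category of graded modules and $\per A$ its compact objects. A presentable graded category generated by the twists of a compact object $X$ is equivalent to $\cD(\End^{\gr}X)$.

Graded functors $\cD(A)\to\cD(B)$ are given by graded bimodules, and they are compact precisely when the bimodules are perfect. Perfectness is unaffected by forgetting the grading. In particular, $A$ is smooth if and only if the identity of $\cD(A)$ is a compact graded functor.

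The group $K_0(\per A)$ is a $\BZ[t^{\pm1}]$-module by $[X(1)]=t^{-1}[X]$. The graded Euler form
\[
\chi(X,Y)=\sum_{i,j}(-1)^i\dim\Hom(X,\Sigma^iY(j))\,t^j
\]
is linear in $Y$, and antilinear in $X$ for the involution $t\mapsto t^{-1}$.

If $K$ is an ungraded functor between graded categories, set $K^{(i)}=(i)\circ K\circ(-i)$. Then $\Ind K=\bigoplus_{i\in\BZ}K^{(i)}$ is a graded functor.

\begin{Lemma}
\label{lem:compact}
Let $p$ be a functor whose right adjoint $p^R$ preserves colimits. The operations $K\mapsto\Ind K$, $K\mapsto pK$, and $K\mapsto Kp^R$ preserve compact functors.
\end{Lemma}

\begin{proof}
Their right adjoints are the forgetful functor, $K\mapsto p^RK$, and $K\mapsto Kp$. These preserve colimits.
\end{proof}

We need some facts about Hochschild homology and periodic cyclic homology. Both are formed without regard to weights, and $\dim\HP$ means $\dim\HP_0+\dim\HP_1$.

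\begin{Theorem}
\label{thm:HH}
Let $A$ be a dg algebra.
\begin{enumerate}
\item {\rm(Shklyarov \cite{S})} If $A$ is proper, the Euler form of two perfect modules is a bilinear function of their Chern characters in $\HH_0(A)$.
\item {\rm(Kaledin \cite{Ka}, see also \cite{M})} If $A$ is smooth and proper, then $\dim\HH_*(A)=\dim\HP(A)$.
\item {\rm(Keller \cite{Ke})} A localisation sequence of dg categories gives a long exact sequence in $\HP$.
\item {\rm(Goodwillie \cite{Go})} If $A$ is connective and $\H^0(A)$ is finite dimensional with $s$ simple modules, then $\dim\HP(A)=s$. Derivations act trivially on $\HP$, so if $A$ is graded with non-negative weights, then $\HP(A)=\HP(A_0)$.
\end{enumerate}
\end{Theorem}

Finally, let $R$ be a connective commutative dg $k$-algebra. Let $\cS(R)$ be the space of smooth and proper $R$-linear dg categories up to Morita equivalence; these are fully dualisable in the Morita $(\infty,2)$-category of $R$. For a space $Y$, write $LY$ for the free loop space. Its homotopy quotient $(LY)_{hS^1}$ classifies oriented circles with a map to $Y$.

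\begin{Theorem}
\label{thm:Lurie}
A family $a:Y\to\cS(R)$ determines a field theory $Z_a$ on $2$-framed manifolds with a map to $Y$. It has the following properties.
\begin{enumerate}
\item A closed framed surface with a map to $Y$ has an invariant in the space $\Omega^\infty R$, and this varies continuously in families.
\item The group $\operatorname{SO}(2)$ acts on $\cS(R)$. Rotating the framings has the same effect on $Z_a$ as acting on $a$. A generator of $\pi_1\operatorname{SO}(2)$ acts on $a$ by its Serre automorphism.
\item Circles with the product framing give a local system $\cH$ of perfect $R$-modules on $(LY)_{hS^1}$. Its fibre at a loop is Hochschild homology with coefficients in the monodromy of $a$. If a torus is a bundle of such circles over a circle, then its invariant is the trace of the monodromy of $\cH$ around the base. This also holds in families.
\item A family $E$ of perfect objects of $a$ gives a section $\ch(E):R\to\cH$ over $(LY)_{hS^1}$, naturally in $a$. Up to homotopy, the underlying section over $LY$ is additive on triangles. Tensoring $E$ with a local system of invertible $R$-modules multiplies this section by the holonomy.
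\end{enumerate}
\end{Theorem}

Parts (1)--(3) are the cobordism hypothesis and its standard consequences \cite[thms.\ 2.4.6 and 2.4.18, cor.\ 2.4.10, sec.\ 4.2]{L}. Part (4) is the functoriality and additivity of the $S^1$-invariant trace, see \cite{HSS} and \cite{TV}.

\section{The graded Cartan determinant}
\label{sec:det}

This section is independent of cluster tilting theory.

\begin{Theorem}
\label{thm:det}
Let $A$ be a smooth and proper graded dg algebra. Assume that $K_0(\per A)$ is generated over $\BZ[t^{\pm1}]$ by objects $E_1,\ldots,E_N$, and that $\dim\HH_*(A)\leqslant N$. If the matrix $C(t)=(\chi(E_i,E_j))$ has determinant $\pm t^\beta$, then $\beta=0$.
\end{Theorem}

\begin{proof}
The Serre functor of $\per A$ is given by the graded $k$-dual of $A$. Write $[\nu E_j]=\sum_i\Phi_{ij}(t)[E_i]$. Serre duality says $C(t)\Phi(t)=C(t^{-1})^T$. Hence $\det\Phi(t)=t^{-2\beta}$, and
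\begin{equation}
\label{equ:trace}
\tr\bigl(\Phi(1)^{-1}\Phi'(1)\bigr)=-2\beta .
\end{equation}
We will compute this trace as the value of a field theory on a loop of tori.

{\em Step 1: A family.} Let $R=k[\varepsilon]/(\varepsilon^2)$ with $\varepsilon$ in degree $-1$, so $\pi_1\Omega^\infty R=k\varepsilon$ at each base point. The simplicial abelian group $\BG_m(R)$ also has $\pi_1=k\varepsilon$. The element $\varepsilon$ gives a homomorphism $S^1\to\BG_m(R)$, and so a map
\[
Y=BS^1=\BC P^\infty\longrightarrow B\BG_m(R).
\]
Graded complexes are sheaves on $B\BG_m$. Pulling back gives a symmetric monoidal functor from graded complexes to local systems of $R$-modules on $Y$. It sends $A$ to a family $a:Y\to\cS(R)$ with fibre $A\otimes R$. It sends each $E_i$ to a family of perfect objects, and $\nu$ to the Serre automorphism of $a$.

Let $t:LY\to\GL_1(R)$ be the holonomy of the image of $k(-1)$. The space $LY$ is connected, and $t$ maps a generator of $\pi_1LY=\pi_2Y=\BZ$ to $\pm\varepsilon$.

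Since $C(1)$ is invertible, the Chern characters of the $E_i$ are linearly independent by Theorem \ref{thm:HH}(1). They therefore form a basis of $\HH_*(A)$. Consider the map
\begin{equation}
\label{equ:trivial}
(\ch(E_1),\ldots,\ch(E_N)):R^N\longrightarrow\cH
\end{equation}
of local systems on $(LY)_{hS^1}$. It is an equivalence at a constant loop, where $\cH$ is $\HH(A)\otimes R$, and hence everywhere. By Theorem \ref{thm:Lurie}(4), the Serre automorphism acts on $\cH|_{LY}\simeq R^N$ by the matrix $\Phi(t)$, up to homotopy.

{\em Step 2: Two loops of tori.} Let $\cL$ be the space of lattices in $\BC$. For $L\in\cL$, give the torus $\BC/L$ the framing coming from $\BC$. Collapsing the complement of a small disc around $0$ defines a map of degree one
\[
f_L:\BC/L\longrightarrow S^2=\BC P^1\subseteq Y.
\]
This can be done continuously in $L$, so $Z_a$ gives a map $z:\cL\to\Omega^\infty R$. The latter induces a homomorphism $z_*:\H_1(\cL)\to k\varepsilon$.

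The Eisenstein series identify $\cL$ with the complement of the curve $\Delta=g_2^3-27g_3^2=0$ in $\BC^2$. So $\H_1(\cL)\cong\BZ$, by the winding number of $\Delta$. Consider the loops
\[
\rho(u)=e^{2\pi iu}(\BZ+i\BZ),\qquad
\sigma(u)=\BZ+(u+i)\BZ,\qquad 0\leqslant u\leqslant1.
\]
As $\Delta$ has weight $12$, its winding number along $\rho$ is $-12$. The product formula $q\prod(1-q^m)^{24}$ shows that its winding number along $\sigma$ is $1$. Thus
\begin{equation}
\label{equ:12}
z_*[\rho]=-12\,z_*[\sigma].
\end{equation}

{\em Step 3: The loop $\sigma$.} The tori $\BC/\sigma(u)$ are bundles of horizontal circles over a circle, compatibly with $u$. By Theorem \ref{thm:Lurie}(3), the loop $z\sigma$ is obtained by pulling back $\cH$ along a map $S^1\times S^1\to(LY)_{hS^1}$ and taking the trace of the monodromy in one direction. The local system $\cH$ is constant by \eqref{equ:trivial}. So $z\sigma$ is homotopic to a constant loop, and $z_*[\sigma]=0$.

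{\em Step 4: The loop $\rho$.} Identify each $\BC/\rho(u)$ with $W=\BC/(\BZ+i\BZ)$ by rotation. Then $\rho$ rotates the framing of $W$ once. It also composes the map $W\to S^2\to Y$ with a loop of rotations of $S^2$. This second change can be ignored, because $\pi_1\operatorname{Map}(S^2,Y)=\H^1(S^2)=0$. By Theorem \ref{thm:Lurie}(2), we can keep the framing fixed and instead move $a$ around the loop given by its Serre automorphism or the inverse.

The horizontal circles of $W$ define a loop $b:S^1\to LY$. It generates $\pi_1LY$ because $W\to S^2$ has degree one. Hence $g=\Phi(t\circ b)$ is a loop in $\GL_N(R)$, based at $\Phi(1)$, whose class is
\[
\pm\,\Phi(1)^{-1}\Phi'(1)\,\varepsilon\in M_N(k)\varepsilon=\pi_1\GL_N(R).
\]
By Step 1, the loop $z\rho$ is obtained by taking traces of monodromy on the loop in $LB\GL_N(R)$ given by the automorphism $g^{\pm1}$ of the trivial local system on $S^1$.

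At the trivial local system we have
\[
\pi_1LB\GL_N(R)=\pi_1\GL_N(R)\rtimes\GL_N(k).
\]
On the first factor, the trace of monodromy induces the matrix trace. On the second it induces zero, since there it factors through $\pi_1\Omega^\infty k=0$. So \eqref{equ:trace} gives $z_*[\rho]=\pm2\beta\varepsilon$.

Now \eqref{equ:12} and Step 3 give $2\beta=0$ in $k$, whence $\beta=0$.
\end{proof}

\begin{Corollary}
\label{cor:Cartan}
The graded Cartan determinant of a finite dimensional algebra of finite global dimension, with an arbitrary $\BZ$-grading, is $\pm1$.
\end{Corollary}

\begin{proof}
Let $E_1,\ldots,E_N$ be graded lifts of the indecomposable projective modules. They form a basis of the graded Grothendieck group. The graded simple modules are perfect and form the dual basis, so $\det C(t)$ is a unit in $\BZ[t^{\pm1}]$. Theorem \ref{thm:HH}(2) and (4) give $\dim\HH_*=N$, so Theorem \ref{thm:det} applies.
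\end{proof}

\section{The graded dg algebra of a cluster tilting subcategory}
\label{sec:Gamma}

\begin{Setup}
\label{set}
In this section and the next, $\Lambda$ is $\nu_n$-finite. Its derived category $\cD$ is graded by $(1)=\theta$, and $\theta$ also denotes the corresponding bimodule. We fix $e\geqslant1$ as in Definition \ref{def:finite}. The cohomology of $\theta^j$ moves to $-\infty$ as $j\to\infty$. Together with Serre duality this gives, for $X,X'\in\per\Lambda$ and any $m$,
\begin{equation}
\label{equ:escape}
\RHom(X,\theta^jX')\text{ lies in degrees }
\begin{cases}\leqslant-m&\text{for }j\gg0,\\ \geqslant m&\text{for }j\ll0.\end{cases}
\end{equation}
In particular, $\theta$ acts freely on the isomorphism classes of indecomposable objects.

Let $\cU\subseteq\per\Lambda$ be $n$-cluster tilting, with indecomposable objects $T_1,\ldots,T_s$ representing the $\theta$-orbits. Set $T=\bigoplus T_i$ and
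\[
\Gamma=\tau^{\leqslant0}\End^{\gr}(T).
\]
By \eqref{equ:escape}, each $\H^i(\Gamma)$ is finite dimensional. The map $\Gamma\to\End^{\gr}(T)$ gives an adjoint pair of graded functors
\[
q:\cD(\Gamma)\to\cD,\qquad q^R=\RHom^{\gr}(T,-):\cD\to\cD(\Gamma),
\]
with $q\Gamma=T$. Set $hX=\tau^{\leqslant0}q^RX$. The modules $P_i=hT_i$ are the indecomposable summands of $\Gamma$, and form a basis of $K_0(\per\Gamma)$ over $\BZ[t^{\pm1}]$. Let $S_i$ be the simple top of $\H^0(P_i)$.
\hfill $\Box$
\end{Setup}

The next lemma is of a familiar kind; compare \cite[sec.\ 5]{KR} and \cite{T}.

\begin{Lemma}
\label{lem:Gamma}
\begin{enumerate}
\item If $X\in\per\Lambda$, then $hX$ is perfect and $qhX\to X$ is an equivalence.
\item The functor $q^R$ is fully faithful.
\item Each $S_i$ is perfect, and $qS_i=0$.
\item The dg algebra $\Gamma$ is smooth.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) This is clear for $X\in\cU$. The functor $h$ sends each triangle in Lemma \ref{lem:IY} to a triangle, because $\H^0(q^RU_i)\to\H^0(q^RX_i)$ is surjective. The claim follows by descending induction on $i$.

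(2) For perfect $X$, the module $q^RX$ is the colimit of its truncations $\Sigma^{-m}h\Sigma^mX$. So the counit $qq^RX\to X$ is an equivalence by (1). Both functors preserve colimits, so this holds for all $X$.

(3) Choose a morphism $U\to T_i$ in $\cU$ such that $\H^0(hU)\to\H^0(P_i)$ has cokernel $S_i$, and let $X$ be its fibre. Let $V$ be the fibre of $hU\to P_i$. Its truncation triangle is
\[
hX\to V\to\Sigma^{-1}S_i\to\Sigma hX.
\]
The first two terms are perfect, and $q$ sends the first map to an equivalence by (1).

(4) The algebra $\Gamma\otimes\Gamma^{\mathrm{op}}$ is connective with finite dimensional cohomology in each degree. So the bimodule $\Gamma$ has a minimal resolution, whose generators are counted by the cohomology of $S\otimes_\Gamma S$ for $S=\H^0(\Gamma)/\operatorname{rad}$. This is finite dimensional by (3).
\end{proof}

Define a matrix $B(t)$ over $\BZ[t^{\pm1}]$ by $[S_j]=\sum_iB_{ij}(t)[P_i]$. Let $\Theta$ be the action of $\theta$ on $K_0(\per\Lambda)\cong\BZ^r$, and set $f(t)=\det(1-t\Theta)$.

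\begin{Lemma}
\label{lem:B}
\begin{enumerate}
\item We have $0\neq\det B(t)=\pm t^s\det B(t^{-1})$.
\item We have $f(t)=\pm t^rf(t^{-1})$, and $f(t)$ divides $\det B(t)$ in $\BZ[t^{\pm1}]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Writing $\chi$ also for the Euler characteristic of a complex, set
\[
H_{li}=\sum_j\chi\bigl(\tau^{\leqslant0}\RHom(T_l,\theta^jT_i)\bigr)t^j,\qquad
H^+_{li}=\sum_j\chi\bigl(\tau^{>0}\RHom(T_l,\theta^jT_i)\bigr)t^j.
\]
By \eqref{equ:escape}, these lie in $\BZ((t))$ and $\BZ((t^{-1}))$, respectively. Since $H_{li}=\chi(P_l,P_i)$ and $\chi(P_l,S_j)=\delta_{lj}$, we have $HB=1$. Since $qS_j=0$, we have $(H+H^+)B=0$. Hence $H^+B=-1$.

The space $\Hom(T_l,\Sigma^m\theta^jT_i)$ vanishes for $0<m<n$. By Serre duality, it is dual to $\Hom(T_i,\Sigma^{n-m}\theta^{-1-j}T_l)$ for each $m$. Therefore
\[
H^+(t)=(-1)^nt^{-1}H(t^{-1})^T.
\]
Taking determinants in $HB=1$ and $H^+B=-1$ gives the claim.

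(2) The Euler form of $\per\Lambda$ is unimodular and preserved by $\Theta$. So $\Theta$ is conjugate to its inverse transpose, which gives the first statement.

As a $\BZ[t^{\pm1}]$-module, $K_0(\per\Lambda)$ has presentation matrix $1-t\Theta$. By Lemma \ref{lem:Gamma}(1) and (3), the functor $q$ induces a surjection onto it from the cokernel of $B(t)$. Comparing Fitting ideals gives $(\det B)\subseteq(f)$.
\end{proof}

\section{A smooth and proper compactification}
\label{sec:compact}

We continue under Setup \ref{set}. Think of $\Gamma$ as a resolution of a cone over $\cD$. We will glue on a second chart which contains a copy of $\cD$ as the divisor at infinity.

Let $\cF$ be the category of diagrams $N=(\cdots\to N_i\to N_{i+1}\to\cdots)$ in $\cD$, graded by $N(1)_i=\theta N_{i-1}$. The colimit $c:\cF\to\cD$ is a graded functor. Its right adjoint $c^R$ forms constant diagrams and is fully faithful.

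For $X\in\cD$, let $X\langle i\rangle$ be the diagram which is $X$ in positions $\geqslant i$ and zero elsewhere. Then $\RHom(X\langle i\rangle,N)=\RHom(X,N_i)$. Let $FX$ be the cone of $X\langle1\rangle\to X\langle0\rangle$, so $FX$ is $X$ placed in position $0$. We have
\begin{equation}
\label{equ:F}
\RHom(FX,N)=\operatorname{fib}\bigl(\RHom(X,N_0)\to\RHom(X,N_1)\bigr).
\end{equation}

\begin{Definition}
Let $\cX=\cD(\Gamma)\times_{\cD}\cF$ be the fibre product of $q$ and $c$. Its objects are pairs $(N',N)$ with an equivalence $qN'\simeq cN$. Let $\Lambda_1,\ldots,\Lambda_r$ be the indecomposable summands of $\Lambda$, up to isomorphism, and set
\[
E_i=(P_i,T_i\langle0\rangle),\qquad F_a=(0,F\Lambda_a).
\]
Finally, set $E=\bigoplus E_i$, $F=\bigoplus F_a$, and $A=\End^{\gr}(E\oplus F)$.
\hfill $\Box$
\end{Definition}

Denote the projections from $\cX$ to $\cD$, $\cD(\Gamma)$, $\cF$ by $p_0$, $p_1$, $p_2$. Their right adjoints are
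\[
p_0^RX=(q^RX,c^RX),\qquad p_1^RN'=(N',c^RqN'),\qquad p_2^RN=(q^RcN,N).
\]
These preserve colimits, and they are fully faithful by Lemma \ref{lem:Gamma}(2). Writing $e_a=p_a^Rp_a$, we have
\begin{equation}
\label{equ:MV}
\id_{\cX}\simeq e_1\times_{e_0}e_2.
\end{equation}

\begin{Lemma}
\label{lem:proper}
We have $\cX\simeq\cD(A)$, and $A$ is proper. The kernel of $p_1$ is generated by the twists of $F$.
\end{Lemma}

\begin{proof}
An object of $\cX$ with compact components is compact, so $E$ and $F$ are compact. Suppose $\RHom^{\gr}(F,(N',N))=0$. Then $N$ is constant by \eqref{equ:F}, so $\RHom^{\gr}(E,(N',N))=N'$. If $N'=0$, then $N=0$. This proves both statements about generation.

The complexes $\RHom(F,F(j))$, $\RHom(F,E(j))$, and $\RHom(E,F(j))$ have finite dimensional cohomology and vanish unless $j\in\{0,1\}$. The description of morphisms in a fibre product gives
\[
\RHom(E,E(j))=
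\begin{cases}
\tau^{\leqslant0}\RHom(T,\theta^jT)&\text{for }j\leqslant0,\\
\Sigma^{-1}\tau^{>0}\RHom(T,\theta^jT)&\text{for }j>0.
\end{cases}
\]
This has finite dimensional cohomology, and it vanishes for $|j|\gg0$ by \eqref{equ:escape}.
\end{proof}

Smoothness amounts to the gluing being separated. The following criterion will be used to check this.

\begin{Lemma}
\label{lem:telescope}
Let $K$ be a graded functor and $K_0$ a compact ungraded functor between the same graded categories. Let $m\neq0$, and suppose given maps $K_0\to K_0^{(m)}$ and $\eta:K_0\to K$ such that the composite $K_0\to K_0^{(m)}\to K^{(m)}\simeq K$ is homotopic to $\eta$. If the induced map
\[
\operatorname{colim}\bigl(K_0\to K_0^{(m)}\to K_0^{(2m)}\to\cdots\bigr)\longrightarrow K
\]
is an equivalence, then $K$ is a compact graded functor.
\end{Lemma}

\begin{proof}
First grade the categories by $(m)$ instead of $(1)$. The colimit is the cone of an endomorphism of $\bigoplus_{j\in\BZ}K_0^{(jm)}$, so $K$ is compact for this grading by Lemma \ref{lem:compact}. Induction from $m\BZ$ to $\BZ$ preserves compactness. Since $m$ is invertible in $k$, the functor $K$ is a retract of the induction of its restriction.
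\end{proof}

\begin{Lemma}
\label{lem:smooth}
The dg algebra $A$ is smooth.
\end{Lemma}

\begin{proof}
Let $K$ be a graded endofunctor of $\cX$. By \eqref{equ:MV}, it is a finite limit of the functors $e_bKe_a$. Adjunction gives
\[
\operatorname{Map}(\id,e_bKe_a)\simeq\operatorname{Map}(p_bp_a^R,\,p_bKp_a^R).
\]
So $\id_{\cX}$ is compact if each graded functor $p_bp_a^R$ is compact. As $p_0=qp_1$, Lemma \ref{lem:compact} reduces us to $a,b\in\{1,2\}$.

The functor $p_1p_1^R=\id_{\cD(\Gamma)}$ is compact by Lemma \ref{lem:Gamma}(4).

The functor $p_2p_2^R=\id_{\cF}$ has the standard resolution
\[
\bigoplus_iN_i\langle i+1\rangle\to\bigoplus_iN_i\langle i\rangle\to N.
\]
The first two terms are induced from $N\mapsto N_0\langle1\rangle$ and $N\mapsto N_0\langle0\rangle$. These are compact by Lemma \ref{lem:compact}, since $\Lambda$ is smooth. So $\id_{\cF}$ is compact.

Next consider $K=p_1p_2^R=q^Rc$. Let $M=\tau^{\leqslant0}\RHom^{\gr}(T,\Lambda)$, a graded $\Lambda$-$\Gamma$-bimodule. It is perfect over $\Gamma$ by Lemma \ref{lem:Gamma}(1), hence perfect as a bimodule because $\Lambda$ is smooth. So
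\[
K_0(N)=N_0\otimes_\Lambda M
\]
is a compact ungraded functor. It has a natural map $K_0(N)\to q^RN_0\to q^RcN$, and
\[
K_0^{(i)}(N)=(\theta^{-i}N_i\otimes_\Lambda M)(i).
\]
The bimodule $\theta^e\otimes_\Lambda M$ is connective. Its natural map to $\theta^e\otimes_\Lambda q^R\Lambda\simeq(q^R\Lambda)(e)$ therefore factors through $M(e)$. Combined with $N_0\to N_e$, this gives a map $K_0\to K_0^{(e)}$ over $K$.

Fix a weight $w$. By \eqref{equ:escape}, we have $M_{w+i}=\RHom(T,\theta^{w+i}\Lambda)$ for $i\gg0$. Hence $K_0^{(i)}(N)_w=\RHom(T,\theta^wN_i)$ for $i\gg0$. The colimit of these complexes is $K(N)_w$, so Lemma \ref{lem:telescope} applies with $m=e$.

Finally consider $K=p_2p_1^R=c^Rq$. Let $M'=\tau^{\leqslant0}\RHom^{\gr}(\Lambda,T)$, a graded $\Gamma$-$\Lambda$-bimodule with $M'_j=\tau^{\leqslant0}\theta^jT$. It is perfect by the dual of Lemma \ref{lem:Gamma}(1) and the smoothness of $\Lambda$. So
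\[
K_0(N')=(N'\otimes_\Gamma M')_0\langle0\rangle
\]
is a compact ungraded functor with a natural map to $K$, and
\[
K_0^{(-i)}(N')=\bigl(\theta^{-i}(N'\otimes_\Gamma M')_i\bigr)\langle-i\rangle.
\]
As before, connectivity gives a map $M'\otimes_\Lambda\theta^e\to M'(e)$, and hence a map $K_0\to K_0^{(-e)}$ over $K$. For $N'=\Gamma(j)$ and $i\gg0$, we have $K_0^{(-i)}(N')=(\theta^jT)\langle-i\rangle$. The colimit is the constant diagram $c^R\theta^jT=K(N')$. The objects $\Gamma(j)$ generate $\cD(\Gamma)$, so Lemma \ref{lem:telescope} applies with $m=-e$.
\end{proof}

\begin{Lemma}
\label{lem:invariants}
\begin{enumerate}
\item The $s+r$ objects $E_i$ and $F_a$ generate $K_0(\per A)$ over $\BZ[t^{\pm1}]$.
\item We have $\dim\HH_*(A)\leqslant s+r$.
\item Let $C(t)$ be the matrix of $\chi$ on these objects. Then $\det C(t)=\pm t^\beta$ with $2\beta=r-s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
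(1) Let $\cT$ be the thick subcategory of $\cX$ generated by the twists of $F$. By Lemma \ref{lem:proper} and the localisation theorem \cite[thm.\ 2.1]{N}, the sequence $\cT\to\per A\to\per\Gamma$ is a localisation sequence up to direct summands. So
\begin{equation}
\label{equ:K0}
K_0(\cT)\to K_0(\per A)\to K_0(\per\Gamma)
\end{equation}
is exact. The images of the $E_i$ form a basis of the last group. The objects of $\cT$ are the diagrams with finite support and perfect terms, so the $F_a$ generate the first group.

(2) The localisation sequence persists when gradings are forgotten. By \eqref{equ:F}, the dg algebra $\End^{\gr}(F)$ has weights $0$ and $1$, and its part of weight $0$ is Morita equivalent to $\Lambda$. Theorem \ref{thm:HH}(3) and (4) give
\[
\dim\HP(A)\leqslant\dim\HP(\Lambda)+\dim\HP(\Gamma)=r+s.
\]
Now use Theorem \ref{thm:HH}(2), which applies by Lemmas \ref{lem:proper} and \ref{lem:smooth}.

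(3) By Lemma \ref{lem:Gamma}(3), there are compact objects $\widetilde S_j=(S_j,0)$ in $\cX$. By \eqref{equ:K0}, the class $[\widetilde S_j]$ differs from $\sum_iB_{ij}(t)[E_i]$ by a combination of the $[F_a]$. So the matrix of $\chi$ on the objects $\widetilde S_j$ and $F_a$ has determinant
\[
\det B(t^{-1})\,\det C(t)\,\det B(t).
\]

We compute this determinant directly. There are no morphisms in either direction between shifts and twists of $\widetilde S_j$ and $F_a$. Moreover,
\[
\chi(\widetilde S_j,\widetilde S_l)=\sum_iB_{ij}(t^{-1})\,\chi(P_i,S_l)=B_{lj}(t^{-1}).
\]
If $\chi_\Lambda$ is the Euler form of $\per\Lambda$, then \eqref{equ:F} gives
\[
\chi(F_a,F_b)=\chi_\Lambda(\Lambda_a,\Lambda_b)-t\,\chi_\Lambda(\Lambda_a,\theta\Lambda_b).
\]
Since $\chi_\Lambda$ is unimodular, the determinant is $\pm\det B(t^{-1})f(t)$. Cancelling $\det B(t^{-1})$, we obtain
\[
\det C(t)\,\det B(t)=\pm f(t).
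\]
By Lemma \ref{lem:B}(2), the Laurent polynomial $\det C(t)$ is a unit, say $\pm t^\beta$. The two symmetries in Lemma \ref{lem:B} give $\det C(t)=\pm t^{r-s}\det C(t^{-1})$, so $2\beta=r-s$.
\end{proof}

\section{Counting orbits and summands}
\label{sec:count}

We can now prove the first two theorems of the introduction.

\begin{Theorem}
\label{thm:orbits}
Let $\Lambda$ be $\nu_n$-finite. If an $n$-cluster tilting subcategory of $\per\Lambda$ has finitely many $\theta$-orbits of indecomposable objects, then it has exactly $r$.
\end{Theorem}

\begin{proof}
We are in Setup \ref{set}. By Lemmas \ref{lem:proper}, \ref{lem:smooth}, and \ref{lem:invariants}, the graded dg algebra $A$ satisfies the hypotheses of Theorem \ref{thm:det} with $2\beta=r-s$. Hence $s=r$.
\end{proof}

To pass to cluster categories we lift rigid objects. Let $\Omega=\End^{\gr}(\Lambda)=\bigoplus_{j\in\BZ}\theta^j$. The perfect graded $\Omega$-modules form $\per\Lambda$, and the perfect ungraded ones form the triangulated hull $\Cl_n(\Lambda)$. Let $\pi:\per\Lambda\to\Cl_n(\Lambda)$ forget the grading. The category $\Cl_n(\Lambda)$ is Hom-finite by \eqref{equ:escape}.

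The following is a version of \cite[prop.\ 6.1]{KMV}; see also \cite{AO}.

\begin{Lemma}
\label{lem:gradable}
If $X\in\Cl_n(\Lambda)$ satisfies $\Hom(X,\Sigma X)=0$, then $X$ is in the essential image of $\pi$.
\end{Lemma}

\begin{proof}
Represent $X$ by a semi-free dg module. There is a $k$-linear map $\nabla:X\to X$ of degree zero with $\nabla(x\omega)=\nabla(x)\omega+jx\omega$ for $\omega\in\Omega$ of weight $j$. The commutator $[d,\nabla]$ is an $\Omega$-linear cocycle of degree one, hence a coboundary. After correcting $\nabla$, we can assume $[d,\nabla]=0$. Then $X$ is a dg module over the skew polynomial algebra $\Omega[\nabla]$.

Choose a quasi-isomorphism $X\to J$ over $\Omega[\nabla]$ such that $J$ is injective when differentials are forgotten. Since $\Omega[\nabla]$ is free over $k[\nabla]$, each $J^i$ is a divisible $k[\nabla]$-module. The $k[\nabla]$-torsion elements form a dg submodule $J'$, and $J/J'=J\otimes_{k[\nabla]}k(\nabla)$. This quotient is acyclic because each $\H^i(X)$ is finite dimensional. So $J'\simeq X$.

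Now $J'$ is the sum of the generalised eigenspaces $J'_\lambda$ of $\nabla$, and $J'_\lambda\,\Omega_j\subseteq J'_{\lambda+j}$. Choosing representatives for $k/\BZ$ makes $J'$ a graded $\Omega$-module. It is perfect because its underlying ungraded module is.
\end{proof}

\begin{Lemma}
\label{lem:lift}
Let $\pi$ be a triangulated functor between Hom-finite Krull--Schmidt categories. Assume that the source has an autoequivalence $(1)$ with $\pi\circ(1)\simeq\pi$, and that $\pi$ induces isomorphisms $\bigoplus_j\Hom(X,X'(j))\cong\Hom(\pi X,\pi X')$.

If $\pi T$ is $n$-cluster tilting, then so is $\cU=\add\{T(j)\mid j\in\BZ\}$. The $(1)$-orbits of indecomposable objects in $\cU$ correspond bijectively to the isomorphism classes of indecomposable summands of $\pi T$.
\end{Lemma}

\begin{proof}
Each object has non-zero morphisms to or from only finitely many $T(j)$, so $\cU$ is functorially finite. The vanishing of extensions within $\cU$ is inherited from $\pi T$. If $X$ is in either of the two orthogonal categories which should equal $\cU$, then $\id_{\pi X}$ factors through $\add(\pi T)$. Taking components of weight zero shows that $\id_X$ factors through $\cU$, so $X\in\cU$.

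A finite dimensional graded algebra with local part of weight zero is local \cite{GG}. So $\pi$ preserves indecomposable objects. If $X$ and $X'$ are indecomposable and $\pi X\cong\pi X'$, then taking components of weight zero again shows that $X\cong X'(j)$ for some $j$.
\end{proof}

\begin{Theorem}
\label{thm:cluster}
Let $\Lambda$ be $\nu_n$-finite. Each basic $n$-cluster tilting object in $\Cl_n(\Lambda)$ has exactly $r$ indecomposable summands.
\end{Theorem}

\begin{proof}
Since $n\geqslant2$, the object has the form $\pi T$ by Lemma \ref{lem:gradable}. Combine Lemma \ref{lem:lift} with Theorem \ref{thm:orbits}.
\end{proof}

\section{Example: $(n+2)$-angulated categories associated to $n$-representation finite algebras}
\label{sec:ex1}

In this section $\Lambda$ is a connected $n$-representation finite algebra, so it has global dimension at most $n$ and an $n$-cluster tilting module. The latter spans $\cM(\Lambda)$. An $n$-cluster tilting subcategory $\cU\subseteq\per\Lambda$ with $\Sigma^n\cU=\cU$ is $(n+2)$-angulated by \cite[thm.\ 1]{GKO}. One such subcategory is $\cC(\Lambda)=\add\{\Sigma^{nj}\cM(\Lambda)\mid j\in\BZ\}$, see \cite[thm.\ 1.21]{I3}.

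\begin{Theorem}
\label{thm:angulated}
Let $\cU\subseteq\per\Lambda$ be $n$-cluster tilting with $\Sigma^n\cU=\cU$. If the number of $\Sigma^n$-orbits of indecomposable objects in $\cU$ is finite, then it equals the number of indecomposable objects in $\cM(\Lambda)$.
\end{Theorem}

\begin{proof}
By \cite[thm.\ 1.1]{HI}, there are integers $l>0$ and $m$ such that $\Sigma^{-m}\theta^l$ is induced by an automorphism of $\Lambda$. As $\Lambda$ is $\nu_n$-finite, we have $m>0$.

Let $N$ be the number of $\Sigma^n$-orbits in $\cU$. The functor $\theta$ permutes them, so $\theta^{lp}$ fixes each of them for some $p>0$. Comparing cohomological degrees shows that $n$ divides $mp$ and that $\theta^{lp}X\cong\Sigma^{mp}X$ for each indecomposable $X\in\cU$. In particular there are finitely many $\theta$-orbits, so there are $r$ by Theorem \ref{thm:orbits}.

Counting the orbits of $\theta^{lp}$ in two ways gives $lpr=(mp/n)N$. Hence $N=nlr/m$ is independent of $\cU$. For $\cU=\cC(\Lambda)$, it is the number of indecomposable objects in $\cM(\Lambda)$.
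\end{proof}

\section{Example: Graded isolated singularities}
\label{sec:ex2}

Let $Q=k\oplus Q_1\oplus Q_2\oplus\cdots$ be a commutative Gorenstein graded isolated singularity of dimension $d\geqslant3$, with $a$-invariant $a<0$ and completion $\widehat Q$. We take $n=d-1$. The stable category $\sCM^{\BZ}Q$ of graded maximal Cohen--Macaulay modules has Serre functor $\Sigma^{d-1}(a)$, see \cite{IT}. So $\theta$ is the twist $(-a)$.

\begin{Theorem}
\label{thm:sing}
Assume that $\sCM^{\BZ}Q$ is triangle equivalent to $\per\Lambda$, where $\Lambda$ is a finite dimensional algebra of finite global dimension with $r$ simple modules. Then each basic $(d-1)$-cluster tilting Cohen--Macaulay $\widehat Q$-module has $1+r/|a|$ indecomposable summands.
\end{Theorem}

\begin{proof}
We first check that $\Lambda$ is $\nu_n$-finite. Let $X$ be the graded module corresponding to $\Lambda$. We need $\underline{\Hom}(X,\Sigma^iX(j))=0$ for all $i\geqslant0$ when $j\gg0$.

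For each fixed $i$ this holds because the singularity is isolated. For $i\geqslant d$, the space is dual to $\underline{\Hom}(X,\Sigma^{d-1-i}X(a-j))$, and $\Sigma^{d-1-i}X$ is a syzygy of $X$. The weights of all minimal syzygies of $X$ have a common lower bound, and $X$ is finitely generated. So these spaces vanish for $j\gg0$, uniformly in $i$.

Now let $M$ be a basic $(d-1)$-cluster tilting module. It has $\widehat Q$ as a summand, and we let $s$ be the number of other summands. Since $\Ext^1(M,M)=0$, it is the completion of a graded module by \cite[prop.\ 6.1]{KMV}. Apply Lemma \ref{lem:lift} to the completion functor $\sCM^{\BZ}Q\to\sCM\,\widehat Q$. This gives an $n$-cluster tilting subcategory with $s$ orbits under $(1)$, and hence with $s|a|$ orbits under $\theta$. Theorem \ref{thm:orbits} says $s|a|=r$.
\end{proof}

\begin{Corollary}
\label{cor:McKay}
Let $d \geqslant 3$, and let $G \subseteq \operatorname{SL}_d(k)$ be a non-trivial finite group acting freely on $k^d \setminus 0$. For each basic $(d-1)$-cluster tilting Cohen--Macaulay module over $k[[x_1,\ldots,x_d]]^G$, the number of indecomposable summands is the number of irreducible representations of $G$.
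\end{Corollary}

\begin{proof}
The ring $Q=k[x_1,\ldots,x_d]^G$ is a Gorenstein isolated singularity with $a=-d$. Iyama and Takahashi \cite{IT} showed that $\sCM^{\BZ}Q$ has a tilting object whose endomorphism algebra has finite global dimension. By Theorem \ref{thm:sing}, all the modules in question have the same number of summands. By \cite[thm.\ 2.5]{I1}, one of them is the basic module associated to $k[[x_1,\ldots,x_d]]$, and its summands are indexed by the irreducible representations of $G$.
\end{proof}

\end{document}
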